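\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\JJ}{\mathcal J}
\newcommand{\WW}{\mathcal W}
\newcommand{\TT}{\mathsf T}
\newcommand{\vv}{\mathsf v}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\amb}{\mathrm{amb}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
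\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Sl}{Sl}

\begin{document}

\title[Irrationality of Fano weighted complete intersections]
{Irrationality of Fano weighted complete intersections\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth Fano weighted complete intersection of dimension at least three is irrational whenever its index is smaller than its largest degree. This answers a question of Katzarkov and Kontsevich in every dimension and codimension. The obstruction is a $p$-adic birational invariant built from Adams operations in quantum $K$-theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

The theory of atoms of Katzarkov--Kontsevich--Pantev--Yu \cite{KKPY} turns Iritani's blow-up formula \cite{Iri} into obstructions to rationality. Cai--Harder--Lee \cite{CHL} applied it to Fano weighted complete intersection fourfolds. They showed that every smooth member of 18 families is irrational, and that 17 of these families are symplectically irrational. Their proof uses the classification of surfaces, and so is specific to dimension four.

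Throughout, $X=X_{d_1,\ldots,d_c}\subset\PP(a_0,\ldots,a_{n+c})$ is a smooth well-formed complex Fano weighted complete intersection of dimension $n\ge3$, with $c\geq1$, which is not an intersection with a linear cone. Put
\[
 \iota=\sum_i a_i-\sum_jd_j,\qquad d_{\max}=\max_jd_j,\qquad
 \sigma(X)=n-\frac{2\iota}{d_{\max}}.
\]
In ordinary projective space, $\sigma(X)$ is the upper Serre dimension of the residual category \cite{KP}. Katzarkov and Kontsevich asked whether the inequality $\sigma(X)>n-2$, that is $\iota<d_{\max}$, forces irrationality of the very general member, or even of every smooth member; see \cite[Question~1.4]{CHL} and \cite[Section~1]{CCKKM}. The 18 families above are the fourfolds satisfying this inequality.

In higher dimensions, irrationality of every smooth member is known for hypersurfaces of index one \cite{dF}, and for complete intersections of index one and small codimension \cite{Zhu}. Much more is known for very general members; see for instance \cite{Sch,NO,Fia}. We answer the strong form of the question completely.

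\begin{thm}\label{thm:main}
Let $X$ be as above.
\begin{enumerate}
\item If $\iota<d_{\max}$, then $X$ is irrational.
\item If $n$ is odd and $\iota=d_{\max}\ge3$, then $X$ is irrational.
\item If $n=4$ and $\iota<d_{\max}$, then $X$ is symplectically irrational.
\end{enumerate}
\end{thm}

The new case in (3) is $X_{2,6}\subset\PP(1^6,3)$, which was left open in \cite[Remark~4.19]{CHL}. Parts (1) and (2) come from a new birational invariant. To a smooth projective variety $Y$ and a large prime $p$ we attach a finite set $\Sl_p(Y)$ of nonnegative rational numbers, its \emph{slopes}.

\begin{thm}\label{thm:invariance}
If two smooth projective varieties of dimension $n\ge2$ are birational, then for all large $p$ they have the same slopes greater than $n-2$.
\end{thm}

For $\iota<d_{\max}$ and large $p\equiv1\pmod{d_{\max}}$, we show that $\Sl_p(X)=\{0,\sigma(X)\}$.

\begin{cor}\label{cor:sigma}
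If $X$ and $X'$ both satisfy $\iota<d_{\max}$ and are birational, then $\sigma(X)=\sigma(X')$.
\end{cor}

\begin{rem}
The inequality in (1) cannot be replaced by $\iota\le d_{\max}$ in general: intersections of two quadrics in $\PP^5$ are rational, and so are some cubic fourfolds. We do not treat $\iota=d_{\max}$ in even dimensions, and we do not prove symplectic irrationality for $n\ge5$.
\end{rem}

\subsection{Summary}

The Adams operation $\Psi^p$ multiplies a $K$-theory class of codimension $j$ by $p^j$, up to classes of higher codimension. In Section~\ref{sec:slopes} we deform it to an action $\psi$ of the quantum $K$-ring, using the adelic characterization of Givental--Tonita and Givental \cite{GT,GX}. The slope of a local factor of this ring is the $p$-adic valuation of $\psi$ on its socle. Related operations in quasimap theory are due to Bai--Lee \cite{BL}, and their cohomological counterparts were used by Chen \cite{Chen} to study the quantum connection.

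In Section~\ref{sec:birational} we prove Theorem~\ref{thm:invariance}. The local factors created by a birational morphism live in codimensions $1$ through $n-1$, which bounds their slopes by $n-2$. The other factors are compared with those of the target by a Galois argument on a cobordism with a torus action. For a smooth blow-up this cobordism is the master space of \cite{Iri}.

In Section~\ref{sec:wci} we compute the slopes of $X$. The ambient directions are governed by a $q$-hypergeometric equation, and this suffices in odd dimensions. In even dimensions we control the primitive directions by monodromy reduction, following \cite{Hu,CHL}. Symplectic monodromy provides the full orthogonal group in every case we need, including $X_{2,6}$.

\section{Slopes in quantum \texorpdfstring{$K$}{K}-theory}\label{sec:slopes}

\subsection{The permutation-equivariant \texorpdfstring{$J$}{J}-function}

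Let $Y$ be a smooth complex projective variety of dimension $n$. Let $K=K(Y)$ be its topological $K^0$ modulo torsion, with a basis $\phi_1,\dots,\phi_b$ and the unimodular Euler pairing $(\cdot,\cdot)$. We identify $K\otimes\CC$ with $H^{\ev}(Y,\CC)$ by the Chern character.

For a $\lambda$-ring $A$, let $A\{t\}$ be the free $\lambda$-algebra on generators $t^1,\dots,t^b$, completed by degree. Over $\QQ$ the elements $\Psi^kt^i$ are independent variables. The derivations $\partial_i^k=k\,\partial/\partial(\Psi^kt^i)$ are defined over $\ZZ$. Put
\[
 R=R_Y=\ZZ[[Q]]\{t\},\qquad \Psi^kQ^d=Q^{kd},\qquad t=\sum_it^i\phi_i,
\]
where $d$ runs over effective numerical curve classes. Both $R$ and $R/p$ are domains. Properties of a series as a function of $q$ are always meant term by term. A series is \emph{integral} if its coefficients lie in $\ZZ[q^{\pm1},(1-q^k)^{-1}:k\geq1]$.

For a $K$-valued Laurent polynomial $\mathbf t(q)$ with coefficients in the augmentation ideal of a complete $\lambda$-ring containing the Novikov variables, Givental's $J$-function is
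\[
 \JJ(\mathbf t)=1-q+\mathbf t(q)+\sum_{k,d}Q^d\,\ev_{0*}
 \Bigl[\frac{\OO^{\mathrm{vir}}}{1-qL_0}\prod_{i=1}^k\ev_i^*\mathbf t(L_i)\Bigr]^{S_k}.
\]
The push-forward is from $\overline M_{0,1+k}(Y,d)$, and the $L_i$ are the cotangent lines. Let $\mathcal L_Y$ be the range of $\JJ$. Define the matrix $S=S_t$ by $S\phi_i=\partial^1_i\JJ(t)$. It is integral, regular at $q=0$, and equal to $1$ at $q=\infty$. Moreover,
\begin{equation}\label{eq:classical}
 S|_{Q=0}=\frac{\JJ(t)|_{Q=0}}{1-q}=\exp\sum_{k\ge1}\frac{\Psi^k(t)}{k(1-q^k)},
\end{equation}
where $\Psi^k$ acts on both $R$ and $K$, and the class acts by tensor product.

Let $\mathsf S_\tau(z)=1+O(z^{-1})$ be the fundamental solution of big quantum cohomology, so that $z\partial_\xi\mathsf S=\mathsf S\circ(\xi\star)$. A superscript $(m)$ on a matrix means that $\Psi^m$ is applied to its entries, fixing $z$ and the scalars.

\begin{thm}[Givental, Givental--Tonita]\label{thm:givental}\leavevmode
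\begin{enumerate}
\item Every point of $\mathcal L_Y$ has the form $(1-q)S_ty$, where $t$ is independent of $q$ and $y$ is a Laurent polynomial congruent to $1$. The pairing $(S(q^{-1})a,S(q)a')$, for $a,a'\in K$, is independent of $q$.
\item There is a cohomology class $\tau=\tau(t)$, a series over $\QQ$ with constant term in $H^{\ge4}(Y)$, such that near each primitive $m$-th root of unity $\zeta$
\begin{equation}\label{eq:adelic}
 S_t=\Delta_\zeta\,m^{\deg}\,\mathsf S_\tau^{(m)}(z)\,G_\zeta,\qquad z=-m^2\log(q/\zeta).
\end{equation}
Here $m^{\deg}$ acts on $H^{2j}$ by $m^j$, and $G_\zeta$ is an invertible power series in $q-\zeta$. The factor $\Delta_\zeta$ is multiplication by a Laurent series in $q-\zeta$ whose coefficients are characteristic classes of $Y$.
\item Let $N$ be a line bundle on $Y$, and let $\mu$ be a formal variable with $\Psi^k\mu=\mu^k$. Give $N^\vee$ the equivariant weight $\mu$. Twist $\OO^{\mathrm{vir}}$ by the inverse Euler class of $R\Gamma(C,f^*N)$, and multiply $\ev_{0*}$ by $1-N^\vee$. Then multiplication by $\Box=\prod_{j\ge1}(1-q^jN^\vee)$ maps the range of the twisted $J$-function onto $\mathcal L_Y$.
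\end{enumerate}
\end{thm}

Part (1) is in \cite{GVII}, and (3) is \cite[Corollary~3]{GXI}. Part (2) is the adelic characterization \cite[Theorem~1]{GX}, extending \cite{GT}, in matrix form. That theorem places the expansion of $\JJ$ at $q=1$ on the cohomological Lagrangian cone, and its expansion at $\zeta\ne1$ in the image under $\Psi^m$ of the corresponding tangent space, up to the factors $\Delta_\zeta$. Apply it to $t+\epsilon\phi_i$, with $\epsilon^2=0$ and $\Psi^k\epsilon=0$ for $k>1$. This shows that $G_\zeta$ is regular, and it is invertible because it is so at $Q=t=0$.

If the point in (1) is integral, then so are $t$ and $y$. Indeed, in each degree the unknown terms enter as $t+(1-q)y$, and everything else is integral by induction.

For a matrix $C$ of Laurent series in $q-1$, put
\[
 \Fr_\zeta C=G_\zeta^{-1}\,(G_1CG_1^{-1})^{(m)}\,G_\zeta.
\]
The middle factor is written as a series in $z$, and $z$ is then given its meaning near $\zeta$. We define $\Fr_\zeta$ on vectors and covectors in the same way.

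\subsection{Adams operators}

Let $p$ be a prime and $\zeta$ a primitive $p$-th root of unity.

\begin{prop}\label{prop:adams}\leavevmode
\begin{enumerate}
\item The matrix $P_i^k=(1-q^k)S^{-1}\partial_i^kS$ is a polynomial in $q$ of degree less than $k$, with coefficients in $\End(K)\otimes R$.
\item The $P_i^1$ form a basis of a commutative $R$-algebra $B=B_Y$. Over $\CC$, conjugation by $G_1(1)$ identifies it with quantum cohomology at $\tau(t)$.
\item The map $\psi(\sum b^iP_i^1)=\sum\Psi^p(b^i)P_i^p(\zeta)$ satisfies $\psi(b)=(\Fr_\zeta b)|_{q=\zeta}$. In particular, it is a ring homomorphism $B\to\End(K)\otimes R[\zeta]$.
\end{enumerate}
\end{prop}

\begin{proof}
The derivation $\partial^k_i$ kills $\tau^{(m)}$ unless $m\mid k$. By \eqref{eq:adelic}, $S^{-1}\partial_i^kS$ therefore has at most simple poles, located at $q^k=1$. It is integral, regular at $0$ and zero at $\infty$. This proves (1).

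At $q=1$ we obtain $P^1_i=G_1(1)^{-1}(\partial_i^1\tau\star)G_1(1)$. By \eqref{eq:classical}, this is multiplication by $\phi_i$ at $Q=0$. Hence the $\partial^1_i\tau$ form a basis of cohomology, and the vectors $P_i^11$ form a basis of $K\otimes R$. So the structure constants lie in $R$, which proves (2).

Near $\zeta$ we have $z\sim p(1-q^p)$ and $\partial_i^p\mathsf S^{(p)}=p(\partial^1_i\mathsf S)^{(p)}$. Hence $P_i^p(\zeta)=G_\zeta^{-1}(\partial_i^1\tau\star)^{(p)}G_\zeta|_{q=\zeta}$, which is (3).
\end{proof}

The form $(b,b')\mapsto(1,bb'1)$ on $B$ is unimodular, since it is so at $Q=0$. For a character $\chi\colon B\to A$, let $\Theta_\chi\in B\otimes_RA$ be the dual vector. It generates the ideal of elements on which $B$ acts by $\chi$, and this ideal is a direct summand of rank one.

\subsection{Atoms and their slopes}

Choose $0\ne D\in R$ such that $B'=B[1/D]_{\mathrm{red}}$ is finite \'etale over $R[1/D]$, and assume $D\not\equiv0\pmod p$. Consider a point of $\Spec B'/p$, given by a map $B'\to k$ to an algebraically closed field. Since $\Psi^p$ lifts Frobenius, $R\to k$ has a unique Frobenius-equivariant lift to the Witt vectors $W(k)$. By \'etaleness, the point then lifts uniquely to a character $\chi\colon B\to W(k)$. Extend $\psi$ semilinearly to $B\otimes_RW(k)$. Let $v_p$ denote the least valuation of an entry of a matrix, with $v_p(p)=1$.

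\begin{definition}
The \emph{slope} of the point is $v_p(\psi(\Theta_\chi))$. An \emph{atom} of $Y$ is a generic point of $\Spec B'/p$. The set of slopes of the atoms is $\Sl_p(Y)$.
\end{definition}

\begin{lem}\label{lem:slopes}\leavevmode
\begin{enumerate}
\item The slope does not decrease under specialization in $\Spec B'/p$.
\item Let $A$ be a $p$-torsion-free $R$-algebra with a compatible Frobenius lift, such that $A/p$ is a domain in which $D\ne0$. For a character $\chi\colon B\to A$, the slope of its reduction is $v_p(\psi(\Theta_\chi))$, computed in $A[\zeta]$.
\item For large $p$, the atoms coming from reduced factors of $B\otimes\Frac R$ have slope $0$. In particular, $\Sl_p(\PP^n)=\{0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The Frobenius lift extends to the $p$-adic completion of $B'$. All the lifts above therefore factor through one map $B'\to W(B'/p)$. Expand $\psi(\Theta_\chi)$ in the basis $(\zeta-1)^j$, $0\le j\le p-2$. A lower bound for the slope then amounts to the vanishing of finitely many Witt components.

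(2) For $k\supset A/p$, the equivariant lift $A\to W(k)$ preserves $v_p$.

(3) On such a factor $\chi(\Theta_\chi)\ne0$, and this remains true modulo large $p$. So $\Theta_\chi$ is a unit times an idempotent, and the same holds for the nonzero matrix $\psi(\Theta_\chi)$. The quantum cohomology of $\PP^n$ is generically semisimple.
\end{proof}

\section{Birational morphisms}\label{sec:birational}

Let $\pi\colon Y\to Y_0$ be a birational morphism of smooth projective $n$-folds, $n\ge2$. Grade $R=R_Y=\prod_jR^j$ by the degree of $\pi_*d$ with respect to an ample divisor on $Y_0$. The lowest degree of a series defines a valuation $\nu$ on $\Frac(R/p)$. We regard $R^0$ as a quotient of $R$, and put $B^0=B\otimes_RR^0$.

A nonconstant stable map contracted by $\pi$ misses a general point of $Y$. Over $R^0$, the terms of $S$ and $\mathsf S$ with $d\ne0$ therefore kill $\OO_\pt$ and take values of rank zero. The terms with $d=0$ are multiplication operators. Hence $S$, $\mathsf S$, $G_\zeta$ and $B^0$ preserve the flag
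\[
 \ZZ\OO_\pt\subset\ker(\rk)\subset K,
\]
and $B^0$ acts on its first and last quotients by the same character $\chi_\pi$.

Extend $\nu$ to an algebraically closed field $k\supset R/p$. A character $B\to k$ takes values in the valuation ring, and so reduces to a character of $B^0$. Call it \emph{principal} if the reduction is $\chi_\pi$, and \emph{exceptional} otherwise. The slopes of the characters of each kind do not depend on the choices, because the extensions of $\nu$ to an algebraic closure are conjugate.

\subsection{Exceptional characters}

\begin{prop}\label{prop:exceptional}
For large $p$, every exceptional character has slope at most $n-2$.
\end{prop}

\begin{proof}
{\it Step 1. Specialization to two variables.}
Choose $0\ne D_0\in R^0$ such that the local factor of $\chi_\pi$ splits off from $B^0[1/D_0]$. Its idempotent lifts to $e\in B\otimes\widehat R$, where $\widehat R=\prod_jR^j[1/D_0]$. We take $k\supset\widehat R/p$. The exceptional characters are then those that kill $e$.

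Choose a homomorphism of $\lambda$-rings $R\to\ZZ[[x,y]]$ with $DD_0\not\mapsto0$, such that $R^j$ maps into $y^j\ZZ[[x]]$. To obtain one, first replace each $t^i$ by a sum of sufficiently many independent variables. Then send these variables and the $Q^d$ to powers of $x$, with generic positive weights, and let $y$ record the grading.

By the theorems of Puiseux and Eisenstein, applied in $y$ and then in $x$, all characters of $B$ over $\ZZ[[x,y]]$ take values in
\[
 \OO_L[1/l]((x^{1/l}))[[y^{1/l}]]
\]
for some Galois number field $L$ and integer $l$. For large $p$, replace $\OO_L[1/l]$ by its completion at a prime above $p$. The resulting ring has a Frobenius lift $\varphi$, and the reductions of these finitely many characters exhaust the characters over $\mathbb F_p[[x,y]]$.

By going-up for the finite $\widehat R/p$-algebra $(1-e)B\otimes\widehat R/p$, an exceptional character specializes to the reduction of one of these characters $\chi$ with $\chi(e)=0$. Thus $\chi|_{y=0}\ne\chi_\pi$. By Lemma~\ref{lem:slopes}, it suffices to prove $v_p(\psi(\Theta_\chi))\le n-2$.

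{\it Step 2. The leading coefficient.}
Set $y=0$, which can only increase the valuation. The element $\Theta_\chi$ remains nonzero. Since $\chi\ne\chi_\pi$, the generalized $\chi$-eigenspace in $K$ maps isomorphically to that in
\[
 \overline K=\ker(\rk)/\ZZ\OO_\pt.
\]
So $\Theta_\chi$ acts on $\overline K$ by a nonzero series. Let $\Xi x^a$ be its leading term, which is independent of $p$.

At $x=0$, the matrices $G_1$ and $p^{\deg}G_\zeta$ are multiplications by invertible classes. By Proposition~\ref{prop:adams}(3), the leading term of $\psi(\Theta_\chi)$ on $\overline K$ is therefore
\[
 \delta\,p^{\deg}\varphi(\Xi)\,p^{-\deg}\delta^{-1}\,x^{pa},
\]
where $\delta$ is multiplication by an invertible class. Filter $\overline K$ by cohomological degree, so that $F^1=\overline K$ and $F^n=0$. Let $j$ be the largest integer with $\Xi F^i\subset F^{i+j}$ for all $i$. Then $j\le n-2$, and the induced map $\operatorname{gr}\Xi$ is nonzero. Since $\delta$ is scalar on the associated graded, the displayed coefficient induces $p^j\varphi(\operatorname{gr}\Xi)$. For large $p$ this has valuation $j$.
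\end{proof}

\subsection{Principal characters}

\begin{prop}\label{prop:principal}
For large $p$, the set of slopes of the principal characters is $\Sl_p(Y_0)$.
\end{prop}

\begin{proof}
{\it Step 1. The cobordism.}
Write $Y$ as the blow-up of an ideal $\mathcal I$. Blow up $Y_0\times\PP^1$ along $(\mathcal I,w)$, where $w$ is the coordinate on $\PP^1$. Over $w\neq\infty$, the open set on which $\mathcal I$ generates this ideal is the total space of the line bundle $N=\mathcal I\OO_Y$. Let $\WW$ be a $\CC^*$-equivariant projective resolution which is an isomorphism over the smooth locus. Both $Y$ and $Y_0=Y_0\times\{\infty\}$ are fixed components of $\WW$. The general fibre of $\WW\to Y_0$ is a $\PP^1$ joining them.

Let $\mu$ be the weight of $N^\vee$. By the Bia\l ynicki-Birula decomposition, $K_\WW=K^0_{\CC^*}(\WW)/\text{torsion}$ is free over $\ZZ[\mu^{\pm1}]$. By localization,
\begin{equation}\label{eq:fixed}
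 K_\WW\otimes\ZZ((\mu))=\prod_FK(F)((\mu)),
\end{equation}
where $F$ runs over the fixed components. Define $\JJ_\WW$ and $S_\WW$ equivariantly, over $R_\WW=\ZZ[\mu^{\pm1}][[Q]]\{t\}$.

Modulo $(1-\mu)^l$, these are the corresponding objects for the associated $\WW$-bundle over $\PP^{l-1}$, restricted to vertical curve classes. Applying Proposition~\ref{prop:adams} for all $l$, we see that the $P_i^k$ are polynomials over $R_\WW$, that the $P^1_i$ span a commutative algebra $B_\WW$, and that $\psi$ is a ring homomorphism. Define slopes for $B_\WW$ as before.

{\it Step 2. Localization.}
Let $F$ be $Y$ or $Y_0$, and work over $\widetilde R=\ZZ((\mu))[[Q]]\{t\}$. We compute $\JJ_\WW(t)|_F$ by virtual localization \cite{Qu}, following \cite{GII}. Only fixed stable maps sending the marking $0$ to $F$ contribute. Call such a map a \emph{branch} if this marking lies on a component which is not mapped into $F$. Let $\mathbf t_F(q)$ be $t|_F$ plus the contribution of all branches. On a branch $L_0$ has nonzero weight. So $\mathbf t_F$, expanded in $\mu$, is termwise a Laurent polynomial in $q$.

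Every other contributing map consists of a stable map $C\to F$ carrying the marking $0$, with an unordered set of branches attached. Its virtual structure sheaf is the product of those of the pieces. Its virtual normal bundle is the sum of $R\Gamma(C,f^*N_F)$ and, for each branch, the following terms: the virtual normal bundle of the branch, minus $N_F$, plus the line smoothing the node. The last line has Euler class $1-L_iL_0$, where $L_i$ is the cotangent line of $C$ and $L_0$ that of the branch. So attaching a branch inserts its contribution to $\mathbf t_F$ at $q=L_i$. Summing with the symmetric group actions, we find that $\JJ_\WW(t)|_F$ is the $N_F$-twisted $J$-function of $F$ at $\mathbf t_F$.

For $F=Y_0$ the normal bundle is trivial, and the twist cancels; put $\Box=1$ in this case. Theorem~\ref{thm:givental}(1),(3) give
\[
 \Box\,\JJ_\WW(t)|_F=(1-q)S_{t_F}y
\]
with $t_F$ and $y$ integral. These results apply over $\widetilde R$: up to any fixed degree, our series lie in the complete $\lambda$-subring whose part of degree $j$ has coefficients in $\mu^{-aj}\ZZ[[\mu]]$, for some $a$. Differentiating, we obtain
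\begin{equation}\label{eq:restriction}
 \Box\,S_\WW(\cdot)|_F=S_{t_F}\,g_F(q),
\end{equation}
where $g_F$ is termwise an integral Laurent polynomial. At $Q=t=0$ it is restriction to $F$ times an invertible class. Hence $g_F(1)$ and $g_F(\zeta)$ are surjective.

The substitution $t\mapsto t_F$ defines a homomorphism of $\lambda$-rings $R_F\to\widetilde R$. We claim that modulo $p$ it is injective and preserves $\nu$, which is defined on $\widetilde R$ by degree over $Y_0$. Line bundles on $F$ extend to $\WW$, so distinct curve classes remain distinct. At $Q=0$, \eqref{eq:classical} gives $t_Y=t|_Y-N^\vee$ and $t_{Y_0}=t|_{Y_0}$. By \eqref{eq:fixed}, the coordinates of $t|_F$ are part of a system of free generators, and $N^\vee$ is divisible by $\mu$. So the substitution is injective at $Q=0$. The claim follows by considering the lowest Novikov monomial of a series, ordered first by $\nu$ and then by ample degree on $\WW$.

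{\it Step 3. Comparing slopes.}
Apply $\partial_i^1$ and $\partial_i^p$ to \eqref{eq:restriction}, and take the polar parts at $1$ and $\zeta$. The chain rule gives
\[
 g_F(1)P_i^1=\sum_j(\partial_i^1t_F^j)\,P_j^1\,g_F(1),\qquad
 g_F(\zeta)P_i^p(\zeta)=\sum_j\Psi^p(\partial^1_it^j_F)\,P_j^p(\zeta)\,g_F(\zeta).
\]
We obtain a surjective ring homomorphism $B_\WW\otimes\widetilde R\to B_F\otimes\widetilde R$, and $g_F(\zeta)$ intertwines the two maps $\psi$. The idempotent of $F$ in \eqref{eq:fixed} lifts to $e_F\in B_\WW\otimes\widetilde R$. Checking at $Q=t=0$, we see that the surjection identifies $B_F\otimes\widetilde R$ with the factor cut out by $e_F$, and that $g_F(\zeta)$ is an isomorphism on the image of $\psi(e_F)$.

Let $k$ be an algebraic closure of $\Frac(\widetilde R/p)$. It follows that a character $B_F\to k$ has the same slope as the character of $B_\WW$ which it induces.

{\it Step 4. Galois conjugation.}
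Extend $\nu$ to $k$. Let $\chi_F$ be the character of $B_\WW^0$ induced by $\chi_\pi$ for $F=Y$, and by the rank for $F=Y_0$. The rank is the only character of $B_{Y_0}$ at $Q=0$. So the characters of $B_\WW$ reducing to $\chi_{Y_0}$ are exactly those of $B_{Y_0}$. Those reducing to $\chi_Y$ are exactly the principal characters of $B_Y$.

In degree zero over $Y_0$, restriction to a general fibre intertwines $S_\WW$ with the equivariant matrix $S$ of $\PP^1$. Hence $B_\WW^0$ has a quotient of rank two. By \eqref{eq:restriction}, the covector $\rk\circ g_F(1)$ factors through this restriction. So the two characters of the quotient are $\chi_Y$ and $\chi_{Y_0}$.

At $\mu=1$, the discriminant of the quotient is $4Q^{[\PP^1]}(1+\cdots)$, by Proposition~\ref{prop:adams}(2) for $\PP^1$. This has odd order with respect to the degree over $\PP^1$. For $p>2$ the discriminant is therefore not a square in $\Frac(R_\WW/p)$. The residue field of $\nu$ embeds in this field, as ratios of homogeneous elements of equal degree. Thus $\chi_Y$ and $\chi_{Y_0}$ are conjugate over the residue field. The conjugation lifts to the decomposition group of $\nu$, and exchanges the two sets of characters. Conjugate characters define the same point of $\Spec B_\WW/p$, and so have the same slope.
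\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:invariance}]
The two propositions give
\[
 \Sl_p(Y_0)\subset\Sl_p(Y)\subset\Sl_p(Y_0)\cup[0,n-2].
\]
Apply this to a common resolution of the two varieties.
\end{proof}

\section{Fano weighted complete intersections}\label{sec:wci}

From now on $d=d_{\max}$, $\gamma=1/d$, $H=c_1(\OO_X(1))$ and $P=\OO_X(-1)$. Write $H^\ev(X)=H_\amb\oplus V$, where $H_\amb$ is spanned by the powers of $H$, and $V$ is primitive. For odd $n$ we have $V=0$.

Each integer greater than $1$ divides at least as many of the $d_j$ as of the $a_i$; see \cite[Section~2]{PS1}. We can therefore form the multiset
\[
 \Gamma=\{l/d_j:0<l<d_j\}_j\setminus\{l/a_i:0<l<a_i\}_i.
\]
It has $r=n+1-\iota$ elements, the least of which is $\gamma$. It is preserved by $\beta\mapsto1-\beta$, and by multiplication modulo $\ZZ$ by any large prime $p$. We fix such a prime and an isomorphism $\overline\QQ_p\simeq\CC$. Below, $m$ is a power of $p$, and $\zeta$ is a primitive $m$-th root of unity.

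\subsection{Ambient directions}

Let $x_0,\dots,x_n$ be free $\lambda$-ring generators, and put
\[
 I=\sum_{k\ge0}Q^kE(Pq^k)\,
 \frac{\prod_j\prod_{l=1}^{d_jk}(1-P^{d_j}q^l)}{\prod_i\prod_{l=1}^{a_ik}(1-P^{a_i}q^l)},
 \qquad
 E(T)=\exp\sum_{l\ge1}\sum_{j=0}^n\frac{\Psi^l(x_j)T^{jl}}{l(1-q^l)}.
\]
At $x=0$, the mirror theorem \cite[Theorem~1.5]{ZZ} says that $(1-q)I\in\mathcal L_X$. The same holds for all $x$, because the operator $E(Pq^{Q\partial_Q})$ preserves $\mathcal L_X$ \cite[Theorem~3]{GX}. Hence $I=S_{t_0}y$ with $t_0$ and $y$ integral. At $Q=0$ we have $t_0=\sum x_jP^j$ and $y=1$.

Put $\TT=S_{t_0}^{-1}Pq^{Q\partial_Q}S_{t_0}$ and $\xi_0=H+Q\partial_Q\tau(t_0)$. By \eqref{eq:adelic} and the divisor equation,
\begin{equation}\label{eq:shift}
 G_\zeta\TT G_\zeta^{-1}=\zeta^{Q\partial_Q}\exp(-\mathsf D_m/m),\qquad
 \mathsf D_m=\frac zmQ\partial_Q+(\xi_0\star)^{(m)}.
\end{equation}
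This holds at every root of unity, so $\TT$ has no poles there. It therefore acts on
\[
 M=K\otimes\mathfrak o[[Q]]\{x\},\qquad\mathfrak o=\ZZ_p[[q-1]].
\]

In $\mathfrak o[[T-1]]$, the element $1-T^aq^l$ is a unit times $1-q^{l/a}T$ when $p\nmid a$. Also $E(qT)/E(T)$ is an integral unit. After cancelling common factors in the ratio of consecutive terms of $I$, we obtain
\begin{equation}\label{eq:hypergeometric}
 (1-\TT)^{n+1}u_1(\TT)\,y=Q\,u_2(\TT)\prod_{\beta\in\Gamma}(1-q^\beta\TT)\,y.
\end{equation}
Here $u_1,u_2$ are units of $\mathfrak o[[T-1]]\{x\}$ which are termwise polynomial in $T$.

By Weierstrass division, $y,\TT y,\dots,\TT^ny$ span a $\TT$-stable direct summand $M_\amb$, and \eqref{eq:hypergeometric} is its defining relation. Let $M_\pr$ be its orthogonal complement under
\[
 \langle a,a'\rangle=\bigl((S_{t_0}a)(q^{-1}),(S_{t_0}a')(q)\bigr).
\]
For large $p$ this pairing is unimodular on $M_\amb$. It satisfies $\langle\TT^{-1}a,\TT a'\rangle=q^{Q\partial_Q}\langle a,a'\rangle$. The two summands are the preimages of $H_\amb$ and $V$ under $S_{t_0}$. Since $\Delta_\zeta$ is ambient, \eqref{eq:adelic} shows that $\Fr_\zeta$ preserves this decomposition. At $q=1$, equation \eqref{eq:hypergeometric} shows that $\TT$ is cyclic on $M_\amb$, with the eigenvalue $1$ of multiplicity $r$ and $\iota$ further simple eigenvalues.

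Call a covector $\ell$ \emph{flat} if $\ell\circ\TT=q^{Q\partial_Q}\circ\ell$ and $\ell(M_\pr)=0$. Put $k_m=\lfloor m\gamma\rfloor$ and $\gamma_m=m\gamma-k_m\in\Gamma$.

\begin{lem}\label{lem:flat}
There is a flat covector $\ell_m$ with
\[
 \ell_m(y)=\sum_{k\ge0}c_k(q)Q^{-\gamma_m-k},\qquad c_0=1,
\]
which takes values in $Q^{-\gamma_m}\CC((Q))\{x\}[[q-\zeta]]$. Every flat covector with such values is a multiple of $\ell_m$ by a series independent of $Q$. Moreover:
\begin{enumerate}
\item $c_k(\zeta)=0$ for $k>k_m$;
\item if $m=p$ and $k\le k_p$, then $c_k$ is $(1-q)^{\iota k}$ times a unit of $\mathfrak o\{x\}$;
\item if $p\equiv1\pmod d$, then $\ell_m=\ell_1$ for all $m$, and all $c_k$ lie in $\mathfrak o\{x\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Substitute a series $\sum_{k\in\ZZ}c_kQ^{-\gamma_m-k}$ in \eqref{eq:hypergeometric}. Since $\gamma_m\in\Gamma$, the recursion forces $c_k=0$ for $k<0$. It determines the other $c_k$ from $c_0$, which proves uniqueness. For $c_0=1$, the symmetry of $\Gamma$ gives
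\[
 c_k=\text{unit}\cdot\prod_{i=0}^{k-1}\frac{(1-q^{\gamma_m+i})^{n+1}}{\prod_{\beta\in\Gamma}(1-q^{\gamma_m+\beta+i})}.
\]
The numerator of the $i$-th factor vanishes at $\zeta$ exactly when $i\equiv k_m\pmod m$. Write $\beta=m\beta'-\lfloor m\beta'\rfloor$ with $\beta'\in\Gamma$. The corresponding denominator vanishes exactly when $i\equiv k_m+\lfloor m\beta'\rfloor$. Since $\beta'\le1-\gamma$, this number lies in $[k_m,m)$. Hence
\[
 \operatorname{ord}_\zeta c_k\ge\iota\cdot\#\{0\le i<k:i\equiv k_m\ (\mathrm{mod}\ m)\}.
\]
This proves (1), and shows that the series is a finite sum modulo each power of $q-\zeta$. It satisfies the defining relation of $M_\amb$, and so defines $\ell_m$.

In case (2), no exponent in the product is divisible by $p$. In case (3), $\gamma_m=\gamma$ for all $m$, so $c_k$ has no pole at any root of unity of $p$-power order. Each $1-q^a$ is a unit of $\mathfrak o$ times a product of cyclotomic polynomials of such orders. Hence $c_k\in\mathfrak o\{x\}$.
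\end{proof}

Let $\ell_m^\vee$ be the vector with $\langle\ell_m^\vee,\cdot\rangle=\ell_m$, and put $N_m=\ell_m^\vee\otimes\ell_m$. This is an endomorphism of rank one which commutes with $\TT$.

\begin{prop}\label{prop:constant}
We have $\Fr_\zeta N_1=\kappa_\zeta N_m$ for a unit $\kappa_\zeta\in\CC\{x\}[[q-\zeta]]$. For $m=p$,
\[
 v_p(N_p(\zeta))=0,\qquad v_p(\kappa_\zeta(\zeta))=\sigma_p:=n-\frac{2\iota\lfloor p/d\rfloor}{p-1}.
\]
\end{prop}

\begin{proof}
The operators $\mathsf D_m$ are topologically nilpotent in $Q$, $z$ and $x$. Taking the logarithm of \eqref{eq:shift} at $q=1$, we see that $\ell_1G_1^{-1}$ intertwines $\mathsf D_1$ with $zQ\partial_Q$. So $(\ell_1G_1^{-1})^{(m)}$ intertwines $\mathsf D_m$ with $\frac zmQ\partial_Q$, and its entries are fixed by $\zeta^{Q\partial_Q}$. Hence $\Fr_\zeta\ell_1$ is flat, and is a multiple of $\ell_m$ by Lemma~\ref{lem:flat}. The same argument applies to $\ell_1^\vee$. The factor $\kappa_\zeta$ is a unit because $\Fr_\zeta N_1$ is nonzero at $x=0$, $q=\zeta$.

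Let $m=p$. Lemma~\ref{lem:flat}(1),(2) give $v_p(N_p(\zeta))=0$. At $Q=0$ we have $\TT^jy=P^j$, so the lowest terms in $Q$ are
\[
 \ell_1(1)=Q^{-\gamma}(\rk+O(Q)),\qquad
 \ell_p(\zeta)=c_{k_p}(\zeta)\,Q^{-p\gamma}(\rk+O(Q)).
\]
At $Q=0$, the vector dual to $\rk$ is $\varepsilon\OO_\pt$ for a unit $\varepsilon\in\ZZ\{x\}$. Writing $\OO_\pt$ also for multiplication by this class, we obtain
\begin{equation}\label{eq:leading}
 N_1(1)=Q^{-2\gamma}(\varepsilon\OO_\pt+O(Q)),\qquad
 N_p(\zeta)=c_{k_p}(\zeta)c_{k_p}(\zeta^{-1})Q^{-2p\gamma}(\varepsilon\OO_\pt+O(Q)).
\end{equation}
By \eqref{eq:classical}, $\psi(\OO_\pt)=p^n\OO_\pt$ at $Q=0$. So $\kappa_\zeta(\zeta)c_{k_p}(\zeta)c_{k_p}(\zeta^{-1})$ is $p^n$ times a unit. Now use Lemma~\ref{lem:flat}(2).
\end{proof}

\subsection{Odd-dimensional case}

\begin{thm}\label{thm:odd}
If $n$ is odd, then $\Sl_p(X)=\{0,\sigma_p\}$ for all large $p$.
\end{thm}

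\begin{proof}
The $P^j$ form a basis of $K\otimes\ZZ_p$, so $t\mapsto t_0$ is an invertible change of generators over $\ZZ_p$. By \eqref{eq:shift}, the cyclic operator $\TT|_{q=1}$ lies in $B$, and therefore generates it. The matrix $Q^{2\gamma}N_1(1)$ commutes with it, and so lies in $B$. It has rank one, and has a unit entry by \eqref{eq:leading}. Hence it is a unit times $\Theta_\chi$, where $\chi(\TT)=1$. By Proposition~\ref{prop:constant} and Lemma~\ref{lem:slopes}(2), this atom has slope $\sigma_p$. The other factors of $B$ are generically reduced.
\end{proof}

\subsection{Monodromy}

Assume from here through Theorem~\ref{thm:even} that $n\ge4$ is even and $\iota<d$. Then $r\ge2$ and $\sigma(X)>2$.

\begin{prop}\label{prop:monodromy}
The genus-zero Gromov--Witten potential of $X$ is $O(V)$-invariant.
\end{prop}

\begin{proof}
By \cite[Theorem~1.2]{PST}, $|\OO_X(1)|$ has a smooth member. We may assume that it is cut out by a coordinate $w_0$ of weight one. Setting $w_0=0$ in the equations of $X$ gives a weighted homogeneous map $f\colon\CC^{n+c}\to\CC^c$, which defines an isolated complete intersection singularity. We identify $\CC^{n+c}$ with the chart $w_0=1$. The closure of $f^{-1}(0)$ is then smooth away from the origin.

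Let $f+g_\lambda$ be a versal deformation which includes the constant perturbations. Let $\rho$ be a compactly supported smooth function equal to $1$ near the origin. For small $\lambda$ outside the discriminant, the closure of $\{f+\rho g_\lambda=0\}$ is a smooth compact symplectic submanifold for a K\"ahler form on the ambient orbifold. Indeed, it is complex where $\rho$ is locally constant, and elsewhere it is $C^1$-close to a complex submanifold. For constant $g_\lambda$, interpolating between $\rho$ and $1$ deforms it to a smooth member of the family of $X$.

Gromov--Witten invariants are symplectic deformation invariants, so the potential is invariant under the monodromy group of the singularity. This group is generated by the reflections in the vanishing cycles. These cycles form one orbit up to sign and span the middle homology of the Milnor fibre \cite[Chapter~7]{Loo}. By weighted homogeneity, the Milnor fibre is diffeomorphic to the complement of the hyperplane section. So its middle homology maps onto $V$.

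The potential is also invariant under the Hodge circle, which acts on $H^{i,j}$ with weight $i-j$, because virtual classes are algebraic. This action is nontrivial. Indeed, by \cite[Theorem~1.6]{PS2}, the Hodge diamond is diagonal in our dimensions only for quadrics and intersections of two quadrics, and these have $\iota>d$.

The stabilizer of the potential in $O(V)$ is thus an infinite algebraic group. It has an orbit of non-isotropic vectors which spans $V$, and it contains the reflections in them. Such a group equals $O(V)$ by \cite[Lemme~4.4.2]{Del}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
By \cite[Theorem~1.1]{CHL}, only $X_{2,6}\subset\PP(1^6,3)$ remains. It has index one and $\dim V=1303$. It is excluded in \cite[Section~4]{CHL} only in order to obtain the $O(V)$-invariance of the potential, \cite[Proposition~4.4]{CHL}. Proposition~\ref{prop:monodromy} supplies this, so the proof of \cite[Theorem~4.18]{CHL} applies unchanged.
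\end{proof}

\subsection{Monodromy reduction}

In this subsection we work in quantum cohomology, with the Poincar\'e pairing. Let $u\in V$ be the primitive part of $\tau$, and put $s=(u,u)/2$. The potential $\Phi$ depends on $u$ only through $s$. Subscripts denote derivatives. As in \cite{Hu,CHL}, put $\Lambda=\Phi_s$ and $\Theta=\grad\Lambda$.

Let $w\in V$ be a unit vector orthogonal to $u$. Differentiating $\Phi$ gives $w\star w=\Theta$, and $\xi\star w=\Lambda_\xi w$ for $\xi\perp w$. So $d\Lambda$ is multiplicative on the subalgebra $w^\perp$. For constant ambient vectors $\xi,\eta$, this gives the first equation below. For $u\star u$ it gives $\partial_s(s(\Theta,\Theta))=0$, and hence the second:
\begin{gather}
 \Phi_{\xi\eta a}g^{ab}\Lambda_b+2s\Lambda_{\xi\eta}\Lambda_s=\Lambda_\xi\Lambda_\eta,\label{eq:wdvv1}\\
 (\Theta,\Theta)=g^{ab}\Lambda_a\Lambda_b+2s\Lambda_s^2=0.\label{eq:wdvv2}
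\end{gather}
Here $a,b$ are summed over a basis of $H_\amb$. These are Hu's reduced WDVV equations. It follows that $\Theta\star\Theta=0$.

At $\tau=0$, the mirror theorem \cite[Theorem~1.1]{Prz} shows that the ambient algebra is generated by $H$. It has one local factor of length $r$ and $\iota$ reduced factors. The same holds at the generic point of $u=0$, by the Euler flow argument of \cite[Lemma~2.11 and Corollary~4.10]{CHL}, which does not depend on the dimension. The character of the non-reduced factor is $d\Lambda$. Let $\mathfrak m$ be its kernel in the ambient algebra.

By the same mirror theorem, after removing the exponential factor $e^{\Lambda/z}$, the small quantum differential operator is
\[
 (zQ\partial_Q)^{n+1}-\mathrm{const}\cdot Q\prod_{\beta\in\Gamma}(zQ\partial_Q+\beta z).
\]
It has a solution in $Q^{-\gamma}\QQ[[z^\iota/Q]]$ with leading term $Q^{-\gamma}$. This defines an ambient vector $\vv$ at $\tau=0$, regular in $z$, whose pairing with $1$ is that solution. Extend it formally in $\tau$ by
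\begin{equation}\label{eq:v}
 z\partial_\xi\vv=(\xi\star-\Lambda_\xi)\vv.
\end{equation}
Then $Q\partial_Q\vv=\partial_H\vv$, and $\vv=h\Theta+z\grad h$ with $h=(\vv,1)$. The function $h$ is $O(V)$-invariant. It is homogeneous of degree $-\iota\gamma$, where $\deg z=1$, $\deg Q=\iota$ and $\deg s=2-n$. Put
\[
 \mathsf N=\vv(-z)\otimes(\vv(z),\cdot),\qquad\text{so that}\qquad z\partial_\xi\mathsf N=[\mathsf N,\xi\star].
\]

\begin{prop}\label{prop:dichotomy}
The vector $\vv$ is regular in $z$ on $u=0$. Moreover, one of the following holds.
\begin{enumerate}
\item[(i)] $\mathsf N$ is regular in $z$. At the generic point, the big quantum algebra has one non-reduced factor and $\iota$ reduced factors.
\item[(ii)] For $e\ne0,4$, the part of $\mathsf N$ of degree $e$ in $u$ has a pole of order less than $e/2$. The part of degree $4$ has a double pole with coefficient $\varrho s^2\,\mathsf N|_{u=z=0}$, where $\varrho\ne0$ is a series over $\QQ$.
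\end{enumerate}
\end{prop}

\begin{proof}
{\it Step 1. Ambient directions.}
Work on $u=0$, and suppose that $\vv$ is regular up to some order in $\tau$. The equation in $Q$ shows that $H\star-\Lambda_H$ kills $\vv|_{z=0}$ to that order. Since $H$ generates the ambient algebra, so does every $\xi\star-\Lambda_\xi$ with $\xi$ ambient. By \eqref{eq:v}, $\vv$ is regular to the next order.

The pairing $(\vv(-z),\vv(z))$ is independent of $Q$ and $\tau$. Its exponents in $Q$ lie in $-2\gamma+\ZZ$, so it vanishes if $d>2$. If $d=2$, then $\iota=1$, and the pairing is a multiple of $z^{n-1}$ by homogeneity. It is even in $z$, so again it vanishes. Thus $\vv$ is isotropic.

{\it Step 2. The case $r\ge3$.}
Put $\Lambda'=\Lambda-\Lambda(0)$ and $L_\tau=\mathsf S_0^{-1}\mathsf S_\tau(H^\ev(X)[[z]])$, with coefficients in $\CC((Q))[[\tau]]$. Let $\vv_0=Q^\gamma\vv(-z)|_{\tau=0}$, and let $\theta$ be its constant term. Regularity of $\vv$ means that $e^{\Lambda'/z}\vv_0\in L_\tau$. We also have $e^{\Lambda'/z}w\in L_\tau$ for $w\in V$ orthogonal to $u$.

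There is $\mathsf R\in1+z\End(H_\amb)[[z]]$ with $\mathsf R^*(-z)\mathsf R(z)=1$ and $\mathsf R\vv_0=\theta$. It is constructed order by order. At odd orders one needs a symmetric operator with a prescribed value on $\theta$. At even orders one needs a skew one, and isotropy is the condition for it to exist. Extend $\mathsf R$ by the identity on $V$.

By \cite{Bar,GF}, the spaces $\mathsf RL_\tau$ are the spaces $\mathsf S'(H^\ev(X)[[z]])$ of another formal Frobenius manifold, with fundamental solution $\mathsf S'=1+O(z^{-1})$. The two manifolds are related by an $O(V)$-equivariant change of coordinates which respects the products. For the rest of this step we use the new flat coordinates and the new potential $\Phi'$. It also satisfies \eqref{eq:wdvv1} and \eqref{eq:wdvv2}.

For a constant vector $a$, the condition $e^{\Lambda'/z}a\in\mathsf RL_\tau$ is equivalent to $\mathsf S'a=e^{\Lambda'/z}a$. Taking $a=w$ gives $\Phi'_s=\Lambda'$. Taking $a=\theta$ and using Step~1, we find that $\Lambda'=(\tau,\theta)$ on $u=0$, and that $\xi\star\theta=(\xi,\theta)\theta$ there. Write
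\[
 \Lambda'=(\tau,\theta)+\epsilon,\qquad\epsilon=O(s).
\]
If $\vv$ is regular everywhere, the same argument gives $\epsilon=0$. Conversely, if $\epsilon=0$, then $\Phi'=\Phi'|_{s=0}+s(\tau,\theta)$. In that case $\mathsf S'\theta=e^{\Lambda'/z}\theta$ everywhere, and the product is independent of $u$. So (i) holds.

Suppose that $\epsilon=gs^j+O(s^{j+1})$ with $g\ne0$. Equation \eqref{eq:wdvv2} gives
\[
 \partial_\theta\epsilon=-j^2g^2s^{2j-1}+O(s^{2j}).
\]
Integrating in $s$, we see that $\Phi'_{\xi\eta\theta}=O(s^{2j})$ for $\xi,\eta\in\mathfrak m$. Then \eqref{eq:wdvv1} gives $\partial_{\xi\star\eta}\epsilon=O(s^{2j})$, where the product is taken at $u=0$. If $r\ge3$, then $\theta\in\mathfrak m^2$ at the generic ambient point. This contradicts $g\ne0$.

{\it Step 3. The case $r=2$.}
Return to the original coordinates. Pairing \eqref{eq:v} with $w$ for $\xi=w$, and with $\eta$ for ambient $\xi,\eta$, gives
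\begin{gather}
 zh_s=\partial_\Theta h-\Lambda_sh,\label{eq:h1}\\
 zh_{\xi\eta}+\Lambda_\xi h_\eta+\Lambda_\eta h_\xi+\Lambda_{\xi\eta}h=\Phi_{\xi\eta a}g^{ab}h_b+2s\Lambda_{\xi\eta}h_s.\label{eq:h2}
\end{gather}
Write $h=\sum h_{[k]}s^k$ and $f=h_{[0]}|_{z=0}$. Let $\vartheta$ and $\lambda$ be the restrictions of $\partial_\Theta$ and $\Lambda_s$ to $u=0$. By \eqref{eq:h1},
\begin{equation}\label{eq:recursion}
 (k+1)zh_{[k+1]}=(\vartheta+(2k-1)\lambda)h_{[k]}+(\text{terms in }h_{[0]},\dots,h_{[k-1]}).
\end{equation}
If $h$ is regular, then (i) holds by Step~2. Otherwise let $h_{[j]}=g/z+\cdots$ be the first coefficient with a pole.

Suppose $j\ge2$. Then $\vartheta f=\lambda f$. Isotropy and \eqref{eq:h1} give
\[
 \partial_s\bigl(h(-z)h(z)\bigr)=(\grad h(-z),\grad h(z)).
\]
The coefficient of $s^jz^{-2}$ shows that $h_{[j+1]}$ has no double pole. Hence $\vartheta g=(1-2j)\lambda g$ by \eqref{eq:recursion}. For $\xi,\eta\in\mathfrak m$, equation \eqref{eq:h2} gives
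\[
 \partial_{\xi\star\eta}f=\Lambda_{\xi\eta}f,\qquad\partial_{\xi\star\eta}g=(1-2j)\Lambda_{\xi\eta}g.
\]
So $gf^{2j-1}$ is killed by the derivatives along $\Theta$, $\mathfrak m^2$ and the unit. These span $H_\amb$, because $r=2$. As $Q\partial_Q=\partial_H$ on this function, it is a nonzero constant. But its degree is $1+j(\sigma(X)-2)>0$, a contradiction.

Thus $j=1$ and $g=(\vartheta-\lambda)f$. Equation \eqref{eq:wdvv2} gives $\partial_\Theta\Theta=0$ and $\vartheta\lambda=-\lambda^2$. Since $\Theta\star\Theta=0$, equation \eqref{eq:v} gives $\partial_\Theta^2h=0$, and so $\vartheta^2f=0$. Hence $(\vartheta+\lambda)g=0$. By \eqref{eq:recursion}, $h_{[k]}$ has a pole of order less than $k$ for all $k\ge2$.

The part of $\vv$ of degree $e$ in $u$ therefore has a pole of order at most $e/2$. The terms attaining this bound sum to $(f+sg/z)\Theta|_{u=0}$. This gives (ii), with $\varrho=-g^2/f^2$.
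\end{proof}

\subsection{Even-dimensional case}

\begin{thm}\label{thm:even}
If $n$ is even and $\iota<d$, then $\Sl_p(X)=\{0,\sigma(X)\}$ for all large $p\equiv1\pmod d$.
\end{thm}

\begin{proof}
{\it Step 1. Extension to the primitive directions.}
Let $t=t_0+t'$, where $t'$ is the primitive class with free generators as coordinates. Over $\ZZ_p$, the generators $(x,t')$ are related to those of $R$ by an invertible change. Put
\[
 \Sigma=S_{t_0}^{-1}S_t,\qquad N=\Sigma^{-1}N_1\Sigma.
\]
By Proposition~\ref{prop:adams}(1), each coefficient of $\Sigma^{\pm1}$ in $t'$ has a denominator which is a product of factors $1-q^k$, independent of the order in $Q$. Together with Lemma~\ref{lem:flat}(3), this shows that $N$ is well defined, with coefficients in $\mathfrak o[(1-q^m)^{-1}:m=p^a]$. By Weierstrass division, a coefficient with no pole at the roots of unity of $p$-power order lies in $\mathfrak o$. Applying \eqref{eq:adelic} at $t_0$ and at $t$, we deduce from Proposition~\ref{prop:constant} that
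\begin{equation}\label{eq:frobenius}
 \Fr_\zeta N=\kappa_\zeta N.
\end{equation}

We next identify $N$ near $q=1$. The class $\tau(t_0)$ is ambient, because $I$ and the cohomological cone are invariant under $-1\in O(V)$. By \eqref{eq:shift}, $\exp(-\Lambda_{\xi_0})$ is a multiple eigenvalue of $\TT$ on $M_\amb$ at $q=1$. Hence $\Lambda_{\xi_0}=0$, and $(\vv,G_1\cdot)$ is a flat covector at $t_0$. The substitution $\tau=\tau(t)$ in $\vv$ converges by homogeneity, as the constant term of $\tau(t)$ lies in $H^{\ge4}$. By the uniqueness in Lemma~\ref{lem:flat}, at $t'=0$ we have
\begin{equation}\label{eq:compare}
 N=\kappa\,G_1^{-1}\,\mathsf N|_{\tau(t)}\,G_1
\end{equation}
for a unit $\kappa\in\CC\{x\}[[q-1]]$. Both sides satisfy the same differential equations in $t'$, so \eqref{eq:compare} holds for all $t'$.

{\it Step 2. Excluding case {\rm(ii)}.}
Suppose that case (ii) of Proposition~\ref{prop:dichotomy} holds. Specialize $t'=a\phi$, where $\phi$ is a non-isotropic primitive class and $\Psi^ka=a^k$. Write $N=\sum_eN_{[e]}a^e$, and assume $p>4$.

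By \eqref{eq:compare}, $N_{[e]}$ has a pole of order less than $e/2$ at $q=1$ for $e\ne0,4$. Also $z^2N_{[4]}$ has the value $\varrho'N_1(1)$ at $q=1$, where $\varrho'\in\QQ((Q))\{x\}$ is nonzero and independent of $p$. By \eqref{eq:frobenius}, $N_{[4]}$ has no other poles. So $\varrho'$ is $p$-integral by \eqref{eq:leading}, and $v_p(\varrho')=0$ for large $p$.

Again by \eqref{eq:frobenius}, $N_{[4p]}$ is regular at $\zeta$ for $m\ge p^2$. For $m=p$ it has a double pole, and $z^2N_{[4p]}$ has the value $\Psi^p(\varrho')N_1(\zeta)$ there. The matrix
\[
 (1-q)^{2p-3}(1-q^p)^2N_{[4p]}
\]
has no poles, so its coefficients lie in $\mathfrak o$. But $z\sim p(1-q^p)$, so its value at a primitive $p$-th root of unity has valuation $\frac{2p-3}{p-1}-2<0$. This is a contradiction.

{\it Step 3. The slope.}
Thus case (i) holds. By \eqref{eq:compare} and \eqref{eq:frobenius}, $N$ has no poles, and so has coefficients in $\mathfrak o$. The regular flat endomorphism $\mathsf N$ commutes at $z=0$ with all quantum multiplications. Hence $Q^{2\gamma}N(1)$ lies in $B\otimes\ZZ_p((Q))\{x,t'\}$. It has rank one and a unit entry, so it is a unit times $\Theta_\chi$ for a character $\chi$. This is the character of the non-reduced factor, because $\mathsf N^2=0$.

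For $m=p$, equation \eqref{eq:frobenius} gives $\psi(N(1))=\kappa_\zeta(\zeta)N(\zeta)$. The matrix $N(\zeta)$ is congruent to $N(1)$ modulo $\zeta-1$, so it has valuation $0$. By Lemma~\ref{lem:slopes}(2), the slope of $\chi$ is $\sigma_p=\sigma(X)$. The other factors are reduced and have slope $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1),(2) and Corollary~\ref{cor:sigma}]
If $X$ is rational, then Theorem~\ref{thm:invariance} and Lemma~\ref{lem:slopes}(3) show that $X$ has no slope greater than $n-2$ for large $p$.

Suppose $\iota<d$, and take a large prime $p\equiv1\pmod d$. By Theorems~\ref{thm:odd} and~\ref{thm:even}, the number $\sigma(X)$ is the unique slope of $X$ greater than $n-2$. This proves (1). Together with Theorem~\ref{thm:invariance}, it also proves the corollary.

Suppose $n$ is odd and $\iota=d\ge3$, and take a large prime $p\equiv-1\pmod d$. Then
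\[
 \sigma_p=n-2+\frac{2(d-2)}{p-1}>n-2.
\]
By Theorem~\ref{thm:odd}, this proves (2).
\end{proof}

\end{document}
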